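\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{convention}[theorem]{Convention}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bm}[1]{\mathbf{#1}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

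\title{\bf Positive level compressibility and non-ergodic eigenvectors\\ for Gaussian Toeplitz matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Wigner--Dyson universality fails throughout the bulk for Gaussian Toeplitz matrices. Every non-empty local limit of the spectrum has positive compressibility. Most eigenvectors are concentrated on $N^{1-c}$ Fourier modes. The error in the local law is of order $(N\eta)^{-1/2}$ instead of $(N\eta)^{-1}$. The underlying lower bounds hold for a Gaussian diagonal plus an arbitrary real symmetric matrix of displacement rank two.
\end{abstract}

\noindent{\bf AMS Subject Classification (2010):} \texttt{60B20}, \texttt{15B05}, \texttt{82B44}

\section{Introduction}

Correlations between the entries of a random matrix usually leave no trace in its local spectrum. For translation invariant Gaussian ensembles with summable correlations, Ajanki, Erd\H{o}s and Kr\"uger \cite{AEK} proved a local law with error $(N\eta)^{-1}$, delocalization of the eigenvectors in every direction, and bulk universality. Much more general correlations were treated in \cite{AEK2,Che,EKS}, and universality is now known even for polynomials of Wigner matrices \cite{GHW}. This raises the question of what happens when the correlations do not decay at all. The basic example is the Gaussian Toeplitz matrix, with covariance
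\[
\EE\,t_{ij}\overline{t}_{kl}=N^{-1}\,1(i-k=j-l).
\]

Random Toeplitz matrices were proposed for study by Bai \cite{Bai}. Their limiting spectral distribution exists \cite{BDJ,HM} and has a bounded density \cite{SV1}. Polynomial linear statistics \cite{Cha,LSW} and the top eigenvalue \cite{SV2} are also understood. On the local scale in the bulk, the literature we are aware of is numerical and heuristic. Hammond and Miller \cite{HM} observed spacings close to Poisson in the real symmetric case. Bogomolny \cite{Bog} and Bogomolny and Giraud \cite{BG} found that, within each symmetry sector, the model behaves like a disordered system at the Anderson transition. They predicted that the level compressibility and the fractal dimension of the eigenvectors in Fourier space both lie strictly between $0$ and $1$. For Wigner--Dyson matrices these two numbers are $0$ and $1$, respectively.

In this paper we prove the half of this prediction that separates Toeplitz matrices from the Wigner--Dyson classes: the compressibility is positive and the dimension is less than one. We also determine the size of the error in the local law, up to logarithms. Thus all three conclusions of \cite{AEK} fail for this ensemble. We do not prove the two opposite inequalities, and we do not identify the local limit, which is conjectured in \cite{Bog} to be close to the semi-Poisson process.

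In Fourier space a Gaussian Toeplitz matrix is a random diagonal plus an independent hopping term that decays like $1/|k-l|$. This is the critical decay in one dimension \cite{Lev,MFDQS}. The coupling is of order one on every scale, so there is no small parameter. Moreover, the hopping term has only $N$ degrees of freedom and contains no GOE component, so that Dyson Brownian motion is not available. Rigorous work on related long range models concerns off-critical hierarchical ensembles \cite{vSW}, power-law band matrices of large bandwidth \cite{FYY}, and the absence of absolutely continuous spectrum for a critical model at small disorder \cite{AQ}.

Our proofs rest on an exact identity for the resolvent $\bm G$. For suitable real numbers $x_k$,
\begin{equation}\label{eq:intro}
G_{kl}G_{k'l'}-G_{kl'}G_{k'l}
=\frac{(x_k-x_{k'})(x_l-x_{l'})}{(x_k-x_l)(x_{k'}-x_{l'})}\,
\bigl(G_{kk'}G_{ll'}-G_{kl'}G_{k'l}\bigr).
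\end{equation}
The cross ratio is small when $k,k'$ are close to each other and far from $l,l'$. As a consequence, on blocks much shorter than $1/\eta$ all columns of $\bm G$ are nearly multiples of one \emph{real} vector. The sum of $G_{kl}^2$ over such a block therefore has no cancellations. This sum is the response of $G_{kk}$ to a shift of the diagonal on the block, and such shifts cost almost nothing under the Gaussian measure. It follows that the local density of states fluctuates on every scale, and both main results are derived from this.

We use several known ideas. The circulant embedding and its use in spectral averaging are from \cite{BDJ,SV1}, and displacement rank goes back to \cite{KKM}. The a priori bounds are those of Wegner and Minami \cite{Weg,Min,BHS,GV}. Lemma~\ref{lem:weak} is in the spirit of the weak $\mathrm L^1$ bounds in \cite{AENSS}. The variance is bounded from below by a Cram\'er--Rao type inequality, cf.\ \cite{Cac}. The link between the hyperbolic derivative of a Herglotz function and the singularity of its measure is classical, see e.g.\ \cite{AAN}.

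\section{Set-up and main results}

Let $\bm T=(n^{-1/2}t_{i-j})_{i,j=1}^n$, where $t_{-j}=\overline t_j$ and $t_0,\dots,t_{n-1}$ are independent centered Gaussians. We consider two symmetry classes.
\begin{itemize}
\item In the {\bf complex hermitian} case $t_0$ is standard real and the other $t_j$ are standard complex.
\item In the {\bf real symmetric} case all $t_j$ are real, with $\EE\,t_j^2=1+\delta_{j0}$. Then $\bm T$ commutes with the reflection $j\mapsto n+1-j$, and it splits into an even and an odd {\bf sector}.
\end{itemize}
The variable $t_0$ only shifts the spectrum.

We work with a larger class of real symmetric $N\times N$ matrices $\bm H$, defined by three properties.
\begin{itemize}
\item[({\bf G})] {\bf Gaussian diagonal:} $\bm H=\diag(\xi_1,\dots,\xi_N)+\bm W$, where the $\xi_k$ are independent centered Gaussians of variance $\sigma^2>0$, and $\bm W$ is real symmetric and independent of them.
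\item[({\bf D})] {\bf Displacement rank two:} There are deterministic numbers $x_1<\dots<x_N$ such that, with $\bm X=\diag(x_1,\dots,x_N)$, the commutator $[\bm X,\bm W]$ has rank at most two.
\item[({\bf N})] {\bf Regular nodes:} For every $\kappa\in(0,\frac12)$ there is $\Lambda=\Lambda(\kappa)\ge1$ such that, for large $N$,
\[
|x_k-x_{k'}|\le\Lambda|k-k'|,\qquad |x_k-x_l|\ge\Lambda^{-1}|k-l|,
\]
for all $k,k'\in\cR_\kappa:=[\kappa N,(1-\kappa)N]$ and all $1\le l\le N$.
\end{itemize}
The number $\sigma$ and the function $\Lambda$ are the {\bf model parameters}. No assumption is made on the size or the distribution of $\bm W$.

\begin{lemma}[Fourier transform]\label{lem:fourier}
In the discrete Fourier basis, the complex hermitian matrix $\bm T$ satisfies {\rm({\bf G}), ({\bf D})} and {\rm({\bf N})} with $N=n$. In the discrete cosine and sine bases, the same holds for the two sectors of the real symmetric matrix $\bm T$, with $N=n/2+O(1)$. Both statements remain true if an arbitrary independent Toeplitz matrix of the same symmetry class is added to $\bm T$.
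\end{lemma}

All results on $\bm H$ below therefore apply to Toeplitz matrices. We denote the eigenvalues of $\bm H$ by $\lambda_i$ and corresponding real orthonormal eigenvectors by $\bm u^{(i)}$. For $z=\tau+\ii\eta$ with $\eta>0$ we set
\[
\bm G(z):=(\bm H-z)^{-1},\qquad \rho(z):=\frac1{\pi N}\,\EE\im\Tr\bm G(z).
\]

Our first main result concerns the local statistics.

\begin{theorem}[Positive compressibility]\label{thm:comp}
Suppose $\bm H$ satisfies {\rm({\bf G}), ({\bf D})} and {\rm({\bf N})}, and let $\tau_N\in\R$ be arbitrary. Then the point processes $\cX_N:=\sum_i\delta_{N(\lambda_i-\tau_N)}$ are tight. Every subsequential limit $\cX$ is translation invariant, with intensity $\rho_*=\lim\rho(\tau_N+\ii/N)$ along that subsequence. If $\rho_*>0$, then
\begin{equation}\label{eq:comp}
\frac1L\int_0^L\Var\cX([0,s])\,\dd s\ \ge\ c\,L\qquad\text{for all }L\ge1,
\end{equation}
where $c>0$ depends only on $\rho_*$ and the model parameters.
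\end{theorem}

The number variance of the GOE, GUE and GSE bulk limits grows logarithmically \cite{Meh}. Hence $\cX$ is none of these, nor a finite independent superposition of them. The condition on the intensity merely selects the bulk. Indeed, for Gaussian Toeplitz matrices $\EE\Tr\bm H^2\le CN$, so the probability densities $\rho(\,\cdot+\ii\eta)$, $\eta\le1$, are tight. The set where such a density is below $\rho_0$ thus has uniformly small mass when $\rho_0$ is small.

The second main result concerns the eigenvectors.

\begin{theorem}[Non-ergodic eigenvectors]\label{thm:vec}
Suppose $\bm H$ satisfies {\rm({\bf G}), ({\bf D})} and {\rm({\bf N})}. For every bounded interval $I$ and every $\delta>0$ there are $c,\eta_0>0$ such that, for large $N$,
\begin{equation}\label{eq:vec}
\frac1N\,\EE\sum_{i:\,\lambda_i\in I}\ \sum_{k=1}^N|u^{(i)}_k|^2\;1\bigl(|u^{(i)}_k|^2\le N^{c-1}\bigr)\ \le\ \delta .
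\end{equation}
Moreover, for $N^{-1}\le\eta\le\eta_0$,
\begin{equation}\label{eq:ldos}
\frac1N\sum_{k=1}^N\int_I\EE\min\bigl\{\im G_{kk}(\tau+\ii\eta),\,\eta^{-c}\bigr\}\,\dd\tau\ \le\ \delta .
\end{equation}
\end{theorem}

A unit vector has at most $N^{1-c}$ components with $|u_k|^2>N^{c-1}$. So \eqref{eq:vec} says that all but a small fraction of the eigenvectors of $\bm T$ have all but a small part of their mass on $N^{1-c}$ Fourier modes. In contrast, for the ensembles of \cite{AEK} the overlap of an eigenvector with any fixed unit vector is at most $N^{-1/2+o(1)}$.

\begin{corollary}[Singular spectral measures]\label{cor:sing}
Under the same assumptions, let $k$ be uniform on $\{1,\dots,N\}$ and independent of $\bm H$. Every vague limit in distribution of the spectral measures $\sum_i|u_k^{(i)}|^2\delta_{\lambda_i}$ is almost surely singular with respect to Lebesgue measure.
\end{corollary}

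Theorem~\ref{thm:comp} is the microscopic case of a bound that holds on all scales. For a complex random variable we write $\Var F=\EE|F-\EE F|^2$.

\begin{theorem}[Size of the error in the local law]\label{thm:var}
Suppose $\bm H$ satisfies {\rm({\bf G}), ({\bf D})} and {\rm({\bf N})}. For every $\rho_0>0$ there are $c,\eta_0>0$ and $R>1$ such that the following holds for large $N$ and $p\in\{1,2\}$. If $N^{-1}\le\eta\le\eta_0$ and $\rho(\tau+\ii\eta)\ge\rho_0$, then
\begin{equation}\label{eq:lower}
\frac1\eta\int_\eta^{R\eta}\Var\Bigl(\frac1N\Tr\bm G(\tau+\ii y)^p\Bigr)\dd y\ \ge\ \frac{c}{N\eta^{2p-1}} .
\end{equation}
\end{theorem}

For $p=1$ this is sharp up to logarithms.

\begin{proposition}[Matching upper bound]\label{prop:upper}
For the complex hermitian Gaussian Toeplitz matrix, uniformly in $\tau\in\R$ and $N^{-1}\le\eta\le1$,
\[
\Var\Bigl(\frac1N\Tr\bm G(\tau+\ii\eta)\Bigr)\le\frac{C(\log N)^4}{N\eta}.
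\]
\end{proposition}

\begin{convention}[Constants and notation]
Positive constants $c,C$ may depend on the model parameters and on the parameters fixed in the statement at hand. They never depend on $N$, $z$ or $\bm W$. We write $a\lesssim b$ for $a\le Cb$. For index sets $A,B$, the corresponding submatrix of $\bm G$ is $\bm G_{AB}$, and $\bm 1_B$ is the coordinate projection onto $B$. The Hilbert--Schmidt and operator norms are $\|\cdot\|_2$ and $\|\cdot\|$.
\end{convention}

\subsection{Structure of the proof}

In Section~\ref{sec:fourier} we bring $\bm T$ into the form ({\bf G}), ({\bf D}). In Section~\ref{sec:res} we draw two consequences from ({\bf D}): the rows of $\bm G$ extend over at most $C/\eta$ sites, and $\im\bm G$ has nearly rank one on much shorter blocks. In Section~\ref{sec:fluct} we deduce that the diagonal of $\bm G$ responds to shifts of these blocks, and then that it varies with $z$ on the scale $\eta$. The main results follow in Section~\ref{sec:proofs}. Proposition~\ref{prop:upper} is proven in the appendix.

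\section{Mapping $\bm T$ into a matrix of displacement rank two}\label{sec:fourier}

\begin{proof}[Proof of Lemma~\ref{lem:fourier}]
Put
\[
\bm f_\theta:=n^{-1/2}\bigl(\ee^{\ii\theta(j-\frac{n+1}2)}\bigr)_{j=1}^n,\qquad \theta_k:=2\pi k/n .
\]
Let $\bm U$ be the reflection and $\bm S$ the cyclic shift, $(\bm S\bm v)_j=v_{j+1}$. The vectors $\bm f_{\theta_1},\dots,\bm f_{\theta_n}$ are orthonormal, and $\bm S\bm f_{\theta_k}=\ee^{\ii\theta_k}\bm f_{\theta_k}$. For any Toeplitz matrix, $[\bm S,\bm T]$ vanishes outside the last row and the first column, so its rank is at most two.

\emph{Complex hermitian case.} We have $\bm U\overline{\bm T}\bm U=\bm T$ and $\bm U\overline{\bm f}_\theta=\bm f_\theta$. Hence $\bm T$ is real in the basis $(\bm f_{\theta_k})$. Comparing covariances shows that, in distribution,
\begin{equation}\label{eq:embed}
\bm T=\sum_{m=1}^{2n}\zeta_m\,\bm f_{\pi m/n}\bm f_{\pi m/n}^*,
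\end{equation}
where the $\zeta_m$ are independent centered Gaussians of variance $\frac12$. The terms with even $m$ form a diagonal matrix in our basis. This gives ({\bf G}) with $\xi_k=\zeta_{2k}$.

Let $\omega=\ee^{\ii\pi/n}$ and $\bm X=-\ii n(\bm S+\omega)(\bm S-\omega)^{-1}$. This matrix is diagonal in our basis, with
\[
x_k=-n\cot\bigl(\pi(k-\tfrac12)/n\bigr),
\]
so ({\bf N}) holds. The commutator $[\bm X,\bm W]=[\bm X,\bm T]$ is a multiple of $(\bm S-\omega)^{-1}[\bm S,\bm T](\bm S-\omega)^{-1}$, which proves ({\bf D}).

\emph{Real symmetric case.} Now \eqref{eq:embed} holds with $\zeta_m=\zeta_{2n-m}$ and $\zeta_{2n}=\zeta_0$. Here $\zeta_0,\dots,\zeta_n$ are independent, with variance $1$ for $m\in\{0,n\}$ and $\frac12$ otherwise. After normalization, the non-zero vectors among the $\re\bm f_{\theta_k}$, $0\le k\le n/2$, form an orthonormal basis of the even sector. The vectors $\im\bm f_{\theta_k}$ do the same for the odd sector. In both bases the terms with even $m$ are diagonal, with entries $\zeta_{2k}$. Moving the excess variance at the endpoints into $\bm W$ gives ({\bf G}) with $\sigma^2=\frac12$.

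Take $\bm X=-\frac n2(\bm S+\bm S^*)$, whose eigenvalues $-n\cos\theta_k$ satisfy ({\bf N}). Since $\bm S^*=\bm U\bm S\bm U$ and $\bm T=\bm U\bm T\bm U$, the restriction of $[\bm S+\bm S^*,\bm T]$ to a sector is twice the compression of $[\bm S,\bm T]$ to that sector. This proves ({\bf D}).

In both cases an additional independent Toeplitz matrix is absorbed into $\bm W$.
\end{proof}

\section{Properties of the resolvent}\label{sec:res}

From now on we assume ({\bf G}), ({\bf D}) and ({\bf N}). The matrix $\bm G=\bm G(z)$ is complex symmetric, and
\[
\bm J:=\im\bm G=\eta\,\bm G\bm G^*
\]
is real, symmetric and positive definite, with $\|\bm J\|\le1/\eta$. For an index set $A$ we define
\[
g_A:=\Tr\bm G_{AA},\qquad t_A:=\im g_A=\eta\|\bm 1_A\bm G\|_2^2,\qquad \eps_A:=t_A-\|\bm J_{AA}\| .
\]
Thus $\eps_A$ is the sum of all eigenvalues of $\bm J_{AA}$ except the largest.

\subsection{A priori bounds}

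We use the following result, due to \cite{Weg} for $|A|=1$, to \cite{Min} for $|A|=2$, and to \cite{BHS,GV} in general. Suppose a deterministic self-adjoint matrix is perturbed by a diagonal matrix with independent entries whose densities are bounded by $C_0/\pi$. Then, for every index set $A$ and every $z$ in the upper half plane,
\begin{equation}\label{eq:minami}
\EE\det\bm J_{AA}\le C_0^{|A|}.
\end{equation}
We apply it conditionally on $\bm W$, with $C_0$ depending only on $\sigma$.

Summing over principal minors gives $\EE\det(1+\eta\bm J_{AA})\le\ee^{C_0\eta|A|}$. Since $0\le\eta\bm J\le1$, this determinant is at least $2^{\eta t_A}$. Therefore
\begin{equation}\label{eq:moments}
\EE\,t_A\le C_0|A|,\qquad (\EE\,t_A^4)^{1/4}\lesssim|A|+\eta^{-1}.
\end{equation}

\begin{lemma}\label{lem:weak}
For every index set $A$ and every $K>0$ we have $\PP(\|\bm G_{AA}\|_2>K|A|)\le4C_0/K$.
\end{lemma}

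\begin{proof}
Let $s=(K|A|)^{-1}$ and $\bm G'=(\bm H-z-\ii s\bm 1_A)^{-1}$. By the Schur complement formula, $G'_{kk}=(\xi_k-\zeta)^{-1}$, where $\zeta$ is independent of $\xi_k$ and $\im\zeta>0$. Hence $\EE\im G'_{kk}\le C_0$. From $\im\bm G'\ge s\,\bm G'\bm 1_A\bm G'^*$ we get
\[
s^2\,\EE\|\bm G'_{AA}\|_2^2\le C_0s|A|=C_0/K .
\]
Thus $s\|\bm G'_{AA}\|_2\le\frac12$ outside an event of probability $4C_0/K$. When this bound holds, the resolvent identity $\bm G_{AA}=\bm G'_{AA}-\ii s\,\bm G'_{AA}\bm G_{AA}$ yields $\|\bm G_{AA}\|_2\le2\|\bm G'_{AA}\|_2\le1/s$.
\end{proof}

\subsection{Consequences of the displacement structure}

Write $x_{kl}=x_k-x_l$. By ({\bf D}), the antisymmetric matrix
\begin{equation}\label{eq:disp}
(x_{kl}G_{kl})_{k,l}=[\bm X,\bm G]=-\bm G[\bm X,\bm W]\bm G
\end{equation}
has rank at most two.

\begin{lemma}[Range of the resolvent]\label{lem:tail}
For every $\kappa\in(0,\frac12)$ there is $L_0$ such that, for $\eta\le1$,
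\[
\eta\sum_{|k-l|>L_0/\eta}\EE|G_{kl}|^2\le(6C_0+3)\,\kappa N .
\]
\end{lemma}

\begin{proof}
Let $\ell=\lceil1/(\kappa\eta)\rceil$ and choose $L_0$ so that $L_0/\eta\ge\max\{8\Lambda^2+2,\kappa^{-1}\}\,\ell$. If $\ell>\kappa N$ the sum is empty. Otherwise, split $\{1,\dots,N\}$ into intervals with lengths between $\ell$ and $2\ell$. The intervals not contained in $\cR_\kappa$ cover at most $6\kappa N$ sites. By \eqref{eq:moments}, these values of $k$ contribute at most $6C_0\kappa N$.

Let $A\subset\cR_\kappa$ be one of the other intervals, let $k_*\in A$, and put $F=\{l:\dist(l,A)\ge8\Lambda^2\ell\}$. The matrix $(x_{kl}G_{kl}/x_{k_*l})_{k\in A,\,l\in F}$ has rank at most two by \eqref{eq:disp}. By ({\bf N}), its entries differ from $G_{kl}$ by at most $|G_{kl}|/4$. So the squared singular values of $\bm G_{AF}$ beyond the first two sum to at most $\|\bm G_{AF}\|_2^2/16$. The first two are at most $\eta^{-2}$ each. Hence $\|\bm G_{AF}\|_2^2\le3\eta^{-2}$. There are at most $\kappa\eta N$ intervals, so together they contribute at most $3\kappa N$.
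\end{proof}

\begin{lemma}[Rank one on short blocks]\label{lem:rank}
Let $B\subset\cR_\kappa$ be an interval with $\theta:=\eta|B|\le1$. Then $\EE\,\eps_B\le C_\kappa\,\theta^{1/16}|B|$.
\end{lemma}

\begin{proof}
Put $\beta=|B|$ and
\[
Q:=t_B^2-\|\bm J_{BB}\|_2^2=\sum_{k,k'\in B}(J_{kk}J_{k'k'}-J_{kk'}^2).
\]
Since $\|\bm J_{BB}\|_2^2\le t_B\|\bm J_{BB}\|$, we have $Q\ge t_B\eps_B\ge\eps_B^2$. By \eqref{eq:minami}, $\EE\,Q\le C_0^2\beta^2$. We will improve this bound in probability. Lagrange's identity gives
\begin{equation}\label{eq:lagrange}
Q=\frac{\eta^2}2\sum_{k,k'\in B}\sum_{l,l'}|G_{kl}G_{k'l'}-G_{kl'}G_{k'l}|^2 .
\end{equation}
Let $d=\beta\theta^{-1/4}$, $r_l=\dist(l,B)$ and $B^+=\{l:r_l<d\}$. Then $|B^+|\le3d$. The terms of \eqref{eq:lagrange} with $l\in B^+$ or $l'\in B^+$ sum to at most $4\eta\,t_B\|\bm G_{B^+B^+}\|_2^2$.

For the other terms we use \eqref{eq:intro}, which we now derive. An antisymmetric matrix $(a_{kl})$ of rank at most two satisfies the Pl\"ucker relation
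\[
a_{kl}a_{k'l'}-a_{kl'}a_{k'l}=a_{kk'}a_{ll'} .
\]
This applies to $a_{kl}=x_{kl}G_{kl}$ and also to $a_{kl}=x_{kl}$. Eliminating $x_{kl'}x_{k'l}$ between the two relations and dividing by $x_{kl}x_{k'l'}$ gives \eqref{eq:intro}.

We have $|x_{ll'}|\le|x_{kl}|+|x_{k'l'}|+|x_{kk'}|$. So for $l,l'\notin B^+$, assumption ({\bf N}) bounds the cross ratio in \eqref{eq:intro} by $C\beta(r_l^{-1}+r_{l'}^{-1})$. Inserting this into \eqref{eq:lagrange} and using $\eta\sum_{l'}|G_{ll'}|^2=J_{ll}$, we find
\[
Q\lesssim\eta\,t_B\|\bm G_{B^+B^+}\|_2^2+\eta\beta^2\|\bm G_{BB}\|_2^2\,\Sigma+\frac{\beta^2}{d^2}\,t_B^2,
\qquad \Sigma:=\sum_{l\notin B^+}\frac{J_{ll}}{r_l^2}.
\]
Note that $\EE\,\Sigma\lesssim1/d$. Let $K\ge1$. By Markov's inequality and Lemma~\ref{lem:weak}, the bounds
\[
t_B\le K\beta,\qquad\Sigma\le K/d,\qquad\|\bm G_{BB}\|_2\le\|\bm G_{B^+B^+}\|_2\le3Kd
\]
hold outside an event of probability $C/K$. They imply $Q\lesssim K^3\theta^{1/2}\beta^2$. On the exceptional event we use the Cauchy--Schwarz inequality and $\EE\,Q\lesssim\beta^2$. Altogether,
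\[
\EE\,\eps_B\le\EE\sqrt Q\lesssim\bigl(K^{3/2}\theta^{1/4}+K^{-1/2}\bigr)\beta .
\]
The choice $K=\theta^{-1/8}$ finishes the proof.
\end{proof}

\section{Absence of self-averaging}\label{sec:fluct}

Given $\epsilon\in(0,\frac14]$ and $N^{-1}\le\eta\le\epsilon$, we split $\{1,\dots,N\}$ into intervals $B_j$ with lengths between $b:=\lceil\epsilon/\eta\rceil$ and $2b$. We call them {\bf blocks}, and set
\[
\partial_j:=\sum_{k\in B_j}\frac{\partial}{\partial\xi_k},\qquad \Xi_j:=\sum_{k\in B_j}\xi_k .
\]
Then $\partial_j\bm G=-\bm G\bm 1_{B_j}\bm G$, and Gaussian integration by parts reads $\EE\,\partial_jY=\sigma^{-2}\EE\,\Xi_jY$.

We record two deterministic bounds. At any spectral parameter $\tau+\ii y$, for any index set $A$ and for $p,q\le2$,
\begin{equation}\label{eq:deriv}
|\partial_j^q\partial_z^p g_A|\lesssim\frac{t_A}{y^{p+q}}\quad(p+q\ge1),
\qquad\qquad
\sum_j|\partial_j\partial_z^pg_A|\lesssim\frac{t_A}{y^{p+1}},
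\end{equation}
with absolute constants. For the first bound, each term has the form $\Tr\bm 1_A\bm G(\cdots)\bm G\bm 1_A$, with $p+q-1$ resolvents and some projections in the middle. For the second, each term is $\Tr\bm 1_A\bm G^a\bm 1_{B_j}\bm G^{a'}\bm 1_A$ with $a+a'=p+2$, and the sum over $j$ is at most $\|\bm 1_A\bm G^a\|_2\|\bm G^{a'}\bm 1_A\|_2$.

In this section $\cA$ denotes either the partition into blocks or the partition into single sites. The first is used for the eigenvalues, the second for the eigenvectors.

\begin{lemma}[Response to a block shift]\label{lem:response}
For every $\delta>0$ there are $\epsilon$ and $L_0$ with the following property. Write $j\sim A$ if $\dist(A,B_j)\le L_0/\eta$. Then, for $z=\tau+\ii\eta$ with $N^{-1}\le\eta\le\epsilon$ and for both choices of $\cA$,
\[
\sum_{A\in\cA}\EE\Bigl(t_A-\eta\sum_{j\sim A}|\partial_jg_A|\Bigr)_+\le\delta N .
\]
\end{lemma}

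\begin{proof}
Let $\bm\Pi_A$ be the orthogonal projection onto a real top eigenvector of $\bm J_{AA}$. Then
\begin{equation}\label{eq:defect}
\eta\,\|(1-\bm\Pi_A)\bm 1_A\bm G\|_2^2=\eps_A ,
\end{equation}
and the same holds for the transposed expression. Put $\bm Y=\bm G_{AB_j}$. Since $\bm G$ is symmetric, $\partial_jg_A=-\Tr\bm Y\bm Y^{\mathrm t}$.

Decompose $\bm Y=\bm\Pi_A\bm Y\bm\Pi_{B_j}+\bm Y'$. The projections are real, so the two parts are orthogonal for the bilinear trace form as well as for the hermitian one. The first part is a complex multiple of a real matrix. Hence
\[
|\partial_jg_A|\ge\|\bm Y\|_2^2-2\|\bm Y'\|_2^2
\ge\|\bm Y\|_2^2-2\|(1-\bm\Pi_A)\bm Y\|_2^2-2\|\bm Y(1-\bm\Pi_{B_j})\|_2^2 .
\]
We have $t_A=\eta\sum_j\|\bm G_{AB_j}\|_2^2$, and $\eps_A=0$ for a single site. Summing with the help of \eqref{eq:defect} gives
\[
\sum_{A\in\cA}\Bigl(t_A-\eta\sum_{j\sim A}|\partial_jg_A|\Bigr)_+
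\le\eta\sum_{|k-l|>L_0/\eta}|G_{kl}|^2+4\sum_j\eps_{B_j}.
\]

Take $L_0$ from Lemma~\ref{lem:tail} and let $\epsilon\le\kappa/2$. Then $b\le\kappa N$, so the blocks not contained in $\cR_\kappa$ cover at most $6\kappa N$ sites. For those blocks we use $\eps_B\le t_B$ and \eqref{eq:moments}. For the others we use Lemma~\ref{lem:rank}, with $\theta\le4\epsilon$. The expectation of the right hand side is then at most
\[
\bigl((30C_0+3)\kappa+4C_\kappa(4\epsilon)^{1/16}\bigr)N .
\]
It remains to choose first $\kappa$ and then $\epsilon$ small.
\end{proof}

Next we trade the derivative $\partial_j$ for a derivative in $z$. The weight $h$ below will allow us to disregard the sites where $\im G_{kk}$ is already very large.

\begin{proposition}[Fluctuations on every scale]\label{prop:key}
For every $\delta>0$ there are $\epsilon,\eta_0,c>0$ and $R>1$ such that the following holds. Let $h:(0,\infty)\to(0,1]$ be any $C^1$ function with $|u\,h'(u)|\le h(u)$. Let $N^{-1}\le\eta\le\eta_0$, and suppose that
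\begin{equation}\label{eq:mass}
\sum_{A\in\cA}\EE\,h(t_A)\,t_A\ge3\delta N\qquad\text{at }z=\tau+\ii\eta .
\end{equation}
Then for $p\in\{1,2\}$,
\begin{equation}\label{eq:key}
\frac1\eta\int_\eta^{R\eta}\sum_{A\in\cA}\EE\bigl[h(t_A)\,|\partial_z^pg_A|\bigr](\tau+\ii y)\,\dd y\ \ge\ c\,N\eta^{-p}.
\end{equation}
The constants do not depend on $h$.
\end{proposition}

\begin{proof}
Take $\epsilon$ and $L_0$ from Lemma~\ref{lem:response}. The blocks are those of scale $\eta$ and do not change with $y$. For each $A$ the number of $j\sim A$ is bounded by a constant. Since $h\le1$, Lemma~\ref{lem:response} and \eqref{eq:mass} give
\begin{equation}\label{eq:start}
\eta\sum_A\sum_{j\sim A}\EE\,h(t_A)|\partial_jg_A|\ge2\delta N\qquad\text{at }z=\tau+\ii\eta .
\end{equation}

\emph{Step 1.} We expand $\partial_jg_A$ along the vertical line, around $\tau+\ii R\eta$. Taylor's formula and the second bound in \eqref{eq:deriv} yield
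\[
\sum_{j\sim A}|\partial_jg_A(\tau+\ii\eta)|\le\frac{C\,t_A(\tau+\ii R\eta)}{R\eta}
+(R\eta)^{p-1}\int_\eta^{R\eta}\sum_{j\sim A}|\partial_j\partial_z^pg_A(\tau+\ii y)|\,\dd y ,
\]
with an absolute constant $C$. By \eqref{eq:moments}, the first term contributes at most $CC_0N/R$ to \eqref{eq:start}. We fix $R$ so that this is at most $\delta N$.

For $\eta\le y\le R\eta$, the ratio $t_A(\tau+\ii y)/t_A(\tau+\ii\eta)$ lies in $[R^{-1},R]$. By the assumption on $h$, the corresponding values of $h$ also differ by a factor of at most $R$. We conclude that
\begin{equation}\label{eq:step1}
\frac1\eta\int_\eta^{R\eta}\sum_A\sum_{j\sim A}\EE\bigl[h(t_A)|\partial_j\partial_z^pg_A|\bigr](\tau+\ii y)\,\dd y\gtrsim N\eta^{-p-1}.
\end{equation}

\emph{Step 2.} Fix $y\in[\eta,R\eta]$. At $\tau+\ii y$, put $a=\partial_z^pg_A$, $t=t_A$ and $\omega=h(t)^2/t$. By \eqref{eq:deriv} we have $|\partial_jt|\lesssim t/\eta$, and thus $|\partial_j\omega|\lesssim\omega/\eta$. Using \eqref{eq:deriv} again,
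\[
|\omega\,\partial_ja|\lesssim h(t)\,\eta^{-p-1},\qquad|\partial_j(\omega\,\partial_ja)|\lesssim h(t)\,\eta^{-p-2}.
\]
Integration by parts therefore gives
\[
\EE\,\omega|\partial_ja|^2=\EE\,\overline a\,\bigl(\sigma^{-2}\Xi_j\,\omega\,\partial_ja-\partial_j(\omega\,\partial_ja)\bigr)
\lesssim\eta^{-p-2}\,\EE\,h(t)|a|\,(1+\eta|\Xi_j|).
\]
Now $1+\eta|\Xi_j|\le2+(\eta\Xi_j)^4$, where $\EE(\eta\Xi_j)^4\lesssim\eta^2$. Also $|a|\lesssim|A|\eta^{-p-1}$ deterministically. Hence
\[
\EE\,\omega|\partial_ja|^2\lesssim\eta^{-p-2}\bigl(\EE\,h(t)|a|+|A|\eta^{1-p}\bigr).
\]

Finally, $h(t)|\partial_ja|=t^{1/2}(\omega|\partial_ja|^2)^{1/2}$ and $\sum_A\EE\,t_A\lesssim N$. Let $Z$ be the left hand side of \eqref{eq:key}. The Cauchy--Schwarz inequality in \eqref{eq:step1} gives
\[
N^2\eta^{-2p-2}\lesssim N\eta^{-p-2}\bigl(Z+N\eta^{1-p}\bigr).
\]
For sufficiently small $\eta_0$ this implies $Z\gtrsim N\eta^{-p}$.
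\end{proof}

\section{Proofs for eigenvalues and eigenvectors}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:var}]
We apply Proposition~\ref{prop:key} with $h=1$, $3\delta=\pi\rho_0$ and the partition into blocks. For $y\in[\eta,R\eta]$ let $F=\Tr\bm G(\tau+\ii y)^p$. Then $\partial_jF=-\partial_z^pg_{B_j}$. There are at most $CN\eta$ blocks, so \eqref{eq:key} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:grad}
\frac1\eta\int_\eta^{R\eta}\sum_j\EE|\partial_jF|^2\,\dd y\gtrsim N\eta^{-2p-1}.
\end{equation}

To pass from the gradient to the variance, consider
\[
D:=\sum_j\bigl(\sigma^{-2}\Xi_j\,\partial_jF-\partial_j^2F\bigr).
\]
Integration by parts yields the two identities
\begin{align*}
\EE\,\overline{(F-\EE F)}\,D&=\sum_j\EE|\partial_jF|^2,\\
\EE|D|^2&=\sigma^{-2}\sum_j|B_j|\,\EE|\partial_jF|^2+\sum_{i,j}\EE|\partial_i\partial_jF|^2 .
\end{align*}
By \eqref{eq:deriv},
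\[
|\partial_jF|\lesssim t_{B_j}\eta^{-p},\qquad\sum_i|\partial_i\partial_jF|\lesssim t_{B_j}\eta^{-p-1}.
\]
By \eqref{eq:moments}, $\EE\,t_{B_j}^2\lesssim\eta^{-2}$. Thus $\EE|D|^2\lesssim N\eta^{-2p-3}$, and the first identity gives
\[
\Var F\gtrsim N^{-1}\eta^{2p+3}\Bigl(\sum_j\EE|\partial_jF|^2\Bigr)^2 .
\]
We average over $y$ and use Jensen's inequality and \eqref{eq:grad}. The result is $\eta^{-1}\int_\eta^{R\eta}\Var F\,\dd y\gtrsim N\eta^{1-2p}$, which is \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
With $\eta=s/N$ we have $\cX_N([-s,s])\le2\eta\Tr\bm J(\tau_N+\ii\eta)$. So \eqref{eq:moments} gives
\[
\bigl(\EE\,\cX_N([-s,s])^4\bigr)^{1/4}\lesssim s,\qquad s\ge1 .
\]
This proves tightness. Let $f$ be continuous with $|f(x)|\lesssim(1+x^2)^{-1}$. Summing over dyadic shells shows that the part of $\int f\,\dd\cX_N$ coming from $|x|>s$ has $\mathrm L^4$ norm $O(1/s)$. Hence the first two moments of $\int f\,\dd\cX_N$ converge along the subsequence to those of $\int f\,\dd\cX$, and they are bounded locally uniformly in $y$ for the functions $f$ used below.

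Adding $s/N$ to every $\xi_k$ translates $\cX_N$ by $s$. It changes the law of $(\xi_k)$ by $O(|s|N^{-1/2})$ in total variation. So $\cX$ is translation invariant. If $\rho_*$ is its intensity, the choice $f(x)=L/(x^2+L^2)$ shows that $\rho(\tau_N+\ii L/N)\to\rho_*$ for every fixed $L$.

Suppose $\rho_*>0$. We apply \eqref{eq:lower} with $p=2$, $\eta=L/N$ and $\rho_0=\rho_*/2$. Letting $N\to\infty$, we obtain
\begin{equation}\label{eq:limitvar}
\frac1L\int_L^{RL}\Var\int\frac{\cX(\dd x)}{(x-\ii y)^2}\,\dd y\gtrsim L^{-3}.
\end{equation}
Let $\Gamma$ be the Bartlett spectrum of $\cX$ \cite[Section 8.2]{DVJ}. This is the non-negative measure with $\Var\int f\,\dd\cX=\int|\widehat f|^2\dd\Gamma$ for bounded, compactly supported $f$. By the tail bound above, the formula extends to $f(x)=(x-\ii y)^{-2}$, for which $|\widehat f(k)|\le2\pi|k|\ee^{-y|k|}$. So \eqref{eq:limitvar} gives
\[
\int k^2\ee^{-2L|k|}\,\Gamma(\dd k)\gtrsim L^{-3}.
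\]
On the other hand, the left hand side of \eqref{eq:comp} equals
\[
\int\frac2{k^2}\Bigl(1-\frac{\sin kL}{kL}\Bigr)\Gamma(\dd k)
\gtrsim\int\min\{L^2,k^{-2}\}\,\Gamma(\dd k)
\gtrsim L^4\int k^2\ee^{-2L|k|}\,\Gamma(\dd k).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vec}]
Fix a smooth, compactly supported $w\ge0$ that equals one on the $1$-neighborhood of $I$. For $M\ge1$ let
\[
h(u):=\frac1{1+u/M},\qquad\Phi(u):=u\,h(u).
\]
The function $h$ is admissible in Proposition~\ref{prop:key}. The function $\Phi$ is increasing and concave, with $\frac12\min\{u,M\}\le\Phi(u)\le\min\{u,M\}$. Define
\[
\cM(y):=\frac1N\sum_k\int w(\tau)\,\EE\,\Phi\bigl(J_{kk}(\tau+\ii y)\bigr)\,\dd\tau .
\]
We claim that for every $\delta>0$ there are constants $c_1,C_1>0$, independent of $M$, such that for $N^{-1}\le\eta_*\le\frac12$,
\begin{equation}\label{eq:claim}
\cM(\eta_*)\ge\delta\qquad\Longrightarrow\qquad\log M\ge c_1\log(1/\eta_*)-C_1 .
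\end{equation}

\emph{Step 1: Lower bound on each scale.} Suppose $\cM(\eta_*)\ge\delta$, and let $P_s$ be the Poisson kernel. For $y>\eta_*$ we have
\[
J_{kk}(\,\cdot+\ii y)=P_{y-\eta_*}*J_{kk}(\,\cdot+\ii\eta_*),\qquad\int J_{kk}\,\dd\tau=\pi .
\]
By the concavity of $\Phi$,
\[
\cM(y)\ge\cM(\eta_*)-\pi\|P_{y-\eta_*}*w-w\|_\infty .
\]
So there is a constant $y_0>0$ such that $\cM(\eta)\ge\delta/2$ for $\eta_*\le\eta\le y_0$.

Let $3\delta'=\delta/(4\int w)$. Since $\EE\,\Phi(J_{kk})\le C_0$, for such $\eta$ the energies $\tau$ at which \eqref{eq:mass} holds, with $\delta'$ and the partition into sites, have $w\,\dd\tau$-measure at least $\delta/(4C_0)$. At these energies we apply \eqref{eq:key} with $p=1$, followed by the Cauchy--Schwarz inequality and $\EE\,J_{kk}\le C_0$. After decreasing $y_0$ if necessary, we get
\begin{equation}\label{eq:prod}
\int_\eta^{R\eta}\mathcal E(y)\,\dd y\gtrsim\frac1\eta\qquad(\eta_*\le\eta\le y_0),
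\end{equation}
where
\[
\mathcal E(y):=\frac1N\sum_k\int w(\tau)\,\EE\Bigl[\frac{h(J_{kk})}{J_{kk}}\,|\partial_zG_{kk}|^2\Bigr](\tau+\ii y)\,\dd\tau .
\]

\emph{Step 2: Upper bound on the sum over all scales.} Let $\Psi(u)=\int_0^u\log\Phi(v)\,\dd v$. Then $\Psi''(u)=h(u)/u$. From $v/(1+v)\le\Phi(v)\le M$ we get
\[
|\Psi(u)|\le2+u(1+\log M).
\]
Since $J_{kk}=\im G_{kk}$ is harmonic, the Laplacian of $\Psi(J_{kk})$ equals $h(J_{kk})|\partial_zG_{kk}|^2/J_{kk}$.

Put $\gamma(y)=(y-\eta_*)(1-y)$. For any smooth function $f$ on $\R\times[\eta_*,1]$, Green's formula gives
\[
\iint w\gamma\,\Delta f=\iint(w''\gamma-2w)f+(1-\eta_*)\int w(\tau)\bigl(f(\tau,\eta_*)+f(\tau,1)\bigr)\dd\tau .
\]
We take $f=\Psi(J_{kk})$ and use $\int J_{kk}\,\dd\tau=\pi$. This yields
\begin{equation}\label{eq:budget}
\int_{\eta_*}^1\gamma(y)\,\mathcal E(y)\,\dd y\lesssim1+\log M .
\end{equation}

Now let $\eta_a=2R^a\eta_*$ for those integers $a\ge0$ with $R\eta_a\le\min\{y_0,\frac12\}$. On $[\eta_a,R\eta_a]$ we have $\gamma\ge\eta_a/4$. By \eqref{eq:prod}, each of these intervals contributes at least a constant to \eqref{eq:budget}. Their number is $\log(1/\eta_*)/\log R-O(1)$. This proves \eqref{eq:claim}.

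Choosing $M=\eta^{-c_1/2}$ in \eqref{eq:claim}, we find that $\cM(\eta)<\delta$ for all sufficiently small $\eta\ge N^{-1}$. Since $\delta$ was arbitrary, \eqref{eq:ldos} follows.

\emph{Step 3: From the resolvent to the eigenvectors.} Take $\eta=1/N$, $M=N^{c_1/2}$ and $c=c_1/4$. Define
\[
\widetilde J_k(\tau):=\pi\sum_i|u_k^{(i)}|^2\,1\bigl(|u_k^{(i)}|^2\le N^{c-1}\bigr)\,P_\eta(\tau-\lambda_i).
\]
Then $\widetilde J_k\le J_{kk}$ and $\widetilde J_k\le N^{c-1}\Tr\bm J$. Since $\Phi$ is increasing and $\Phi(u)\ge u-u^2/M$,
\[
\sum_k\widetilde J_k\le\sum_k\Phi(J_{kk})+M^{-1}N^{c-1}(\Tr\bm J)^2 .
\]
By \eqref{eq:moments}, $\EE(\Tr\bm J)^2\lesssim N^2$. Moreover, $\pi\,(P_\eta*w)\ge1$ on $I$. We integrate against $w/N$ and take the expectation. This bounds the left hand side of \eqref{eq:vec} by $\cM(\eta)+CN^{-c}\le\delta+CN^{-c}$.

Finally, both \eqref{eq:vec} and \eqref{eq:ldos} remain true when $c$ is decreased, so a common exponent can be chosen.
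\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sing}]
Let $\mu$ be such a limit and fix $K>0$. The Poisson kernel vanishes at infinity, so \eqref{eq:ldos} passes to the limit $N\to\infty$ at fixed $\eta$. For every $\delta>0$ and all sufficiently small $\eta$ we obtain
\[
\EE\int_I\min\{\pi P_\eta*\mu,\,K\}\,\dd\tau\le\delta .
\]
As $\eta\downarrow0$, the function $P_\eta*\mu$ converges almost everywhere to the density of the absolutely continuous part of $\mu$. By Fatou's lemma, and since $\delta$ is arbitrary, this density almost surely vanishes almost everywhere on $I$.
\end{proof}

\appendix
\section{Appendix}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $F=\Tr\bm G(z)$ and use the representation \eqref{eq:embed}. By the Efron--Stein inequality, $\Var F$ is at most the sum of the expected conditional variances given the odd and given the even $\zeta_m$. Conjugation by $\diag(\ee^{\ii\pi j/N})$ exchanges the two families, so the two terms are equal.

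Split $\{1,\dots,N\}$ into at most $2N\eta$ intervals $B$ of length at most $2/\eta$. The quantity $F_B:=\Tr(\bm H_{B^cB^c}-z)^{-1}$ does not depend on $(\xi_k)_{k\in B}$. A second application of Efron--Stein gives $\Var F\le2\sum_B\EE|F-F_B|^2$. It therefore suffices to prove
\begin{equation}\label{eq:app}
\EE|F-F_B|^2\lesssim(\log N)^4\eta^{-2}.
\end{equation}

We first show that $\bm W_{BB^c}$ is close to a matrix of low rank, a familiar property of Cauchy-like matrices \cite{BT}. The nodes are separated by at least one and bounded by $CN^2$. Let $x_*=\max_{k\in B}x_k$. Group the indices $l$ to the right of $B$ into $O(\log N)$ shells $2^a\le x_l-x_*<2^{a+1}$, and put $y_a=x_*+3\cdot2^{a-1}$. For $k\in B$ and $l$ in the $a$-th shell,
\[
\frac1{x_l-x_k}=\sum_{q=0}^{m-1}\frac{(y_a-x_l)^q}{(y_a-x_k)^{q+1}}+\frac{\vartheta_{kl}^m}{x_l-x_k},
\qquad|\vartheta_{kl}|=\Bigl|\frac{y_a-x_l}{y_a-x_k}\Bigr|\le\frac13 .
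\]
We multiply by $(x_l-x_k)W_{kl}$, which has rank at most two, and take $m=\lceil3\log N\rceil$. The indices to the left of $B$ are treated in the same way.

It follows that $\bm H-\bm H_{BB}\oplus\bm H_{B^cB^c}$ is the sum of a symmetric matrix of rank $O((\log N)^2)$ and a symmetric matrix with Hilbert--Schmidt norm at most $N^{-3}\|\bm W\|_2$. By interlacing, a perturbation of rank $r$ changes $F$ by at most $\pi r/\eta$. The second matrix changes $F$ by at most $N^{-5/2}\eta^{-2}\|\bm W\|_2$, and $\EE\|\bm W\|_2^2\le N$. Hence
\[
\EE\bigl|F-F_B-\Tr(\bm H_{BB}-z)^{-1}\bigr|^2\lesssim(\log N)^4\eta^{-2}.
\]

Finally, with $\eta_a=2^a\eta$,
\[
|\Tr(\bm H_{BB}-z)^{-1}|\lesssim|B|+\sum_{a\ge0:\ \eta_a\le2}\im\Tr(\bm H_{BB}-\tau-\ii\eta_a)^{-1}.
\]
The matrix $\bm H_{BB}$ satisfies ({\bf G}), which is all that \eqref{eq:moments} requires. So each of the $O(\log N)$ terms has $\mathrm L^2$ norm $O(1/\eta)$, and \eqref{eq:app} follows.
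\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AENSS} M. Aizenman, A. Elgart, S. Naboko, J. Schenker, G. Stolz, Moment analysis for localization in random Schr\"odinger operators, \emph{Invent. Math.} 163 (2006).
\bibitem{AEK} O. Ajanki, L. Erd\H{o}s, T. Kr\"uger, Local spectral statistics of Gaussian matrices with correlated entries, \emph{J. Stat. Phys.} 163 (2016).
\bibitem{AEK2} O. Ajanki, L. Erd\H{o}s, T. Kr\"uger, Stability of the matrix Dyson equation and random matrices with correlations, \emph{Probab. Theory Related Fields} 173 (2019).
\bibitem{AAN} A. B. Aleksandrov, J. M. Anderson, A. Nicolau, Inner functions, Bloch spaces and symmetric measures, \emph{Proc. London Math. Soc.} 79 (1999).
\bibitem{AQ} H. Ammari, J. Qiu, Absence of absolutely continuous spectrum for one-dimensional capacitance operators with critical long-range interactions, arXiv:2610.09582.
\bibitem{Bai} Z. D. Bai, Methodologies in spectral analysis of large dimensional random matrices, a review, \emph{Statist. Sinica} 9 (1999).
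\bibitem{BT} B. Beckermann, A. Townsend, On the singular values of matrices with displacement structure, \emph{SIAM J. Matrix Anal. Appl.} 38 (2017).
\bibitem{BHS} J. Bellissard, P. Hislop, G. Stolz, Correlation estimates in the Anderson model, \emph{J. Stat. Phys.} 129 (2007).
\bibitem{Bog} E. Bogomolny, Spectral statistics of Toeplitz matrices, arXiv:2006.01006.
\bibitem{BG} E. Bogomolny, O. Giraud, Statistical properties of structured random matrices, arXiv:2012.14322.
\bibitem{BDJ} W. Bryc, A. Dembo, T. Jiang, Spectral measure of large random Hankel, Markov and Toeplitz matrices, \emph{Ann. Probab.} 34 (2006).
\bibitem{Cac} T. Cacoullos, On upper and lower bounds for the variance of a function of a random variable, \emph{Ann. Probab.} 10 (1982).
\bibitem{Cha} S. Chatterjee, Fluctuations of eigenvalues and second order Poincar\'e inequalities, \emph{Probab. Theory Related Fields} 143 (2009).
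\bibitem{Che} Z. Che, Universality of random matrices with correlated entries, \emph{Electron. J. Probab.} 22 (2017).
\bibitem{DVJ} D. J. Daley, D. Vere-Jones, \emph{An Introduction to the Theory of Point Processes}, Vol. I, 2nd ed., Springer, 2003.
\bibitem{EKS} L. Erd\H{o}s, T. Kr\"uger, D. Schr\"oder, Random matrices with slow correlation decay, \emph{Forum Math. Sigma} 7 (2019).
\bibitem{FYY} J. Fan, F. Yang, J. Yin, Localization lengths of power-law random band matrices, arXiv:2604.12248.
\bibitem{GV} G. M. Graf, A. Vaghi, A remark on the estimate of a determinant by Minami, \emph{Lett. Math. Phys.} 79 (2007).
\bibitem{GHW} A. Guionnet, J. Huang, X. Wang, Bulk universality for polynomials of Wigner matrices, arXiv:2612.10014.
\bibitem{HM} C. Hammond, S. J. Miller, Distribution of eigenvalues for the ensemble of real symmetric Toeplitz matrices, \emph{J. Theoret. Probab.} 18 (2005).
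\bibitem{KKM} T. Kailath, S.-Y. Kung, M. Morf, Displacement ranks of matrices and linear equations, \emph{J. Math. Anal. Appl.} 68 (1979).
\bibitem{Lev} L. S. Levitov, Delocalization of vibrational modes caused by electric dipole interaction, \emph{Phys. Rev. Lett.} 64 (1990).
\bibitem{LSW} D.-Z. Liu, X. Sun, Z.-D. Wang, Fluctuation of eigenvalues for random Toeplitz and related matrices, arXiv:1010.3394.
\bibitem{Meh} M. L. Mehta, \emph{Random Matrices}, 3rd ed., Elsevier, 2004.
\bibitem{Min} N. Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, \emph{Comm. Math. Phys.} 177 (1996).
\bibitem{MFDQS} A. D. Mirlin, Y. V. Fyodorov, F.-M. Dittes, J. Quezada, T. H. Seligman, Transition from localized to extended eigenstates in the ensemble of power-law random banded matrices, \emph{Phys. Rev. E} 54 (1996).
\bibitem{SV1} A. Sen, B. Vir\'ag, Absolute continuity of the limiting eigenvalue distribution of the random Toeplitz matrix, \emph{Electron. Commun. Probab.} 16 (2011).
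\bibitem{SV2} A. Sen, B. Vir\'ag, The top eigenvalue of the random Toeplitz matrix and the sine kernel, \emph{Ann. Probab.} 41 (2013).
\bibitem{vSW} P. von Soosten, S. Warzel, The phase transition in the ultrametric ensemble and local stability of Dyson Brownian motion, \emph{Electron. J. Probab.} 23 (2018).
\bibitem{Weg} F. Wegner, Bounds on the density of states in disordered systems, \emph{Z. Phys. B} 44 (1981).
\end{thebibliography}

\end{document}
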